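# Finite-temperature edges of the Mott lobes of ultracold bosons in three-dimensional optical lattices: an exact ideal-gas law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive exact low-temperature asymptotics for the three-dimensional Bose–Hubbard model along the boundaries of its Mott lobes. They hold for every hopping below the tip of a lobe, with no expansion in $t/U$ and no cutoff on the occupation numbers. At low temperature the normal fluid extends to the true ground-state boundary. Near that boundary, the excess density and the momentum distribution converge to those of an ideal Bose gas of quasiparticles, whose mass is at most the bare band mass. At fixed small doping the fluid remains normal down to the Einstein temperature of these quasiparticles, where the rescaled susceptibility diverges. The proofs use a two-replica worldline representation in which the thermal propagator is unwound into a sum of ground-state propagators.

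## I. Introduction

Bosonic atoms in a deep optical lattice realise the Bose–Hubbard (BH) model [1,2]. Its ground state is a Mott insulator inside a sequence of lobes in the plane of hopping and chemical potential [3]. Experiments are done at nonzero temperature, where the insulator gives way to a normal fluid. To interpret them one needs the surface that bounds this fluid, and in particular the way it meets the lobes as $T\to0$.

Polak and Kopeć [4] computed such a surface with a quantum rotor approach. Their method drops amplitude fluctuations and imposes the unit modulus of the phase field only on average, so its error is uncontrolled. It puts the first tip at $t/U=0.03215$, against the Monte Carlo value $0.03408(2)$ [5]. Gerbier [6] described the melting of the lobes within a random-phase approximation. Scaling arguments [3] predict that, away from a tip, the doped insulator behaves as a dilute Bose gas. Rançon and Dupuis [7] developed this prediction into a quantitative theory using a truncated renormalisation-group flow (see also [8]).

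The rigorous results in the literature need a small parameter. Ueltschi [9] treated the interior of the lobes at small $t/U$. Fernández, Fröhlich and Ueltschi [10] located the edge of the first lobe to leading order in $t/U$, with at most two bosons per site. Tong, Kuwahara and Gong [11] proved clustering at high temperature. For the dilute continuum gas, the critical temperature is asymptotically at most the ideal one [12,13], and condensation at some positive temperature was obtained recently [14]. The bounds of [12,13] start from the empty vacuum, where repulsion can only lower the weight of a worldline. A Mott insulator is a correlated vacuum, and that comparison is not available.

The purpose of this paper is to prove the ideal-gas law predicted in [3,7], with its exact constants, along the whole boundary of every lobe except the tip. We use Ginibre's duplication of variables [15] and a worldline form of the switching lemma [16,17], related to the loop representations of quantum spin systems [18]. Switching proofs of correlation inequalities for the quantum XY model were given in [19]. The main new step compares a thermal replica with a ground-state replica while a source travels around the imaginary-time circle, in the manner of a worm update [20].

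## II. The model

On a cubic torus of even side $L$ and volume $V=L^3$, let

$$
H=-t\sum_{x\sim y}a_x^\dagger a_y+\frac U2\sum_x n_x(n_x-1),\qquad K=H-\mu N. \tag{1}
$$

Here $t,U>0$, and the first sum runs over ordered pairs of neighbours. Energies are measured in units of $U$, and $\beta=1/T\ge1$. The thermal propagator is

$$
G(y,\tau)=\langle\mathcal T a_y(\tau)a_0^\dagger(0)\rangle\ge0 .
$$

We write $G(X,Y)=G(Y-X)$ for space-time points, and a hat for the spatial Fourier transform. The density, momentum distribution and order-parameter susceptibility are

$$
\rho=G(0,0^-),\qquad n_k=\hat G(k,0^-),\qquad \chi_L=\int_0^\beta\hat G(0,\tau)\,d\tau .
$$

A point $(T,\mu)$ is called **normal** if $G$ converges as $L\to\infty$ and decays exponentially in $y$, uniformly in $L$ and $\tau$. There is then no condensate.

The Schwarz inequality and convexity in $\tau$ give $G\le\rho+1$. For bounded $\mu$ the density is uniformly bounded. Indeed, the pressure is convex in $\mu$, nonnegative, and bounded above because the hopping term is at least $-6tN$.

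Let $E_L(N)$ be the ground-state energy with $N$ particles. Fix an integer $n\ge1$ and put

$$
\mu_\pm^L=\pm\,[E_L(nV\pm1)-E_L(nV)] .
$$

Our only hypothesis is that the hopping lies below the tip of the $n$th lobe. This means that there are $\mu_0$ and $\Delta>0$ with

$$
\mu_-^L+\Delta\le\mu_0\le\mu_+^L-\Delta\quad\text{for all large }L. \tag{2}
$$

The ground state $\Omega$ with $nV$ particles will be called the **vacuum**. We shift $K$ so that $K\Omega=0$, and denote the vacuum propagator by $g$. It depends on $\mu$ only through a factor $e^{\mu\tau}$.

Put $\ell=\lceil(\ln L)^2\rceil$. A quantity is **negligible** if it is smaller than every inverse power of $L$. Constants $c,C$ do not depend on $L$ or $T$. Distances are taken in the maximum norm, while $k^2$ and $y^2$ are Euclidean. We treat the upper edge, $\mu\ge\mu_0$, and return to the lower one in Sec. V.

## III. Two-replica action and correlation inequalities

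### A. Rotated replicas

Take two copies $a,b$ of the model. Put

$$
c_x=\frac{a_x+b_x}{\sqrt2},\qquad d_x=\frac{a_x-b_x}{i\sqrt2},\qquad m_x=n_x^a+n_x^b .
$$

Up to a constant,

$$
K_a+K_b=-t\sum_{x\sim y}(c_x^\dagger c_y+d_x^\dagger d_y)+\sum_x\Big[\tfrac U2m_x(m_x-1)-\mu m_x-\tfrac U4(c_x^{\dagger2}+d_x^{\dagger2})(c_x^2+d_x^2)\Big]. \tag{3}
$$

In the occupation basis of $c$ and $d$, all off-diagonal elements are nonpositive. The matrix is irreducible once the total number and the parity of the number of $d$ particles are fixed. By the Perron–Frobenius theorem, each such sector has a unique, strictly positive ground state. We need three consequences.

*Convexity.* In the even sector with $2N$ particles, the ground state overlaps the nonnegative vector $(c_0^{\dagger2}+d_0^{\dagger2})^N|0\rangle=(2a_0^\dagger b_0^\dagger)^N|0\rangle$. This vector has $N$ particles in each copy, so the ground state has $H_a+H_b\ge2E_L(N)$. The same sector contains the symmetrised product of the ground states with $N+1$ and $N-1$ particles. Hence $E_L$ is convex, and $K\ge0$ for $\mu_-^L\le\mu\le\mu_+^L$.

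*Monotonicity.* Place the sites at half-integer $x_1$, and let $\theta$ be the reflection $x_1\mapsto-x_1$. Regard a single torus as two copies of its half $0<x_1<L/2$, with $b_x=a_{\theta x}$. Its Hamiltonian is (3) on the half, plus $-t(c_u^\dagger c_u-d_u^\dagger d_u)$ for each site $u$ in the two boundary layers.

The added terms are diagonal, so positivity persists. The parity of the $d$ number is now $\theta$, and $\Omega$ is the positive even ground state. For $x,y$ in the half,

$$
g(y-x,\tau)-g(\theta y-x,\tau)=\langle\mathcal T d_y(\tau)d_x^\dagger\rangle\ge0 .
$$

Thus $g(y,\tau)$ is nonincreasing in each $|y_i|$. This is an inequality of Messager–Miracle-Solé type [21].

*A gap.* At fixed $N\ge1$, let $\psi$ and $\varphi$ be the positive even and odd ground states, with energy difference $\epsilon$. Set

$$
q_x=d_x^\dagger c_x-c_x^\dagger d_x=i(n_x-n_{\theta x}),\qquad f(x_1)=\sum_{x_2,x_3}\langle\varphi,q_x\psi\rangle .
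$$

The sum of $q_x$ over the half commutes with everything except the boundary terms. Its commutator with $K$ gives

$$
\epsilon\sum_{0<x_1<L/2}f(x_1)=2t\sum_u\langle\varphi,(d_u^\dagger c_u+c_u^\dagger d_u)\psi\rangle\ge2t\Big(|f(\tfrac12)|+|f(\tfrac{L-1}2)|\Big).
$$

The middle expression is strictly positive, so $f\not\equiv0$.

Let $S$ be the unit translation along the first axis. Since $S+S^{-1}$ commutes with $\theta$, uniqueness makes $\varphi$ an eigenvector of it, with eigenvalue $2\cos\kappa$ and $\kappa\in(2\pi/L)\mathbb Z$. Therefore $f(x_1)=A\sin\kappa x_1$ with $A\ne0$ and $\kappa\ne0$. The sum on the left is at most $|A|/|\sin(\kappa/2)|$ in modulus, and the right side equals $4t|A\sin(\kappa/2)|$. Hence

$$
\epsilon\ge4t\sin^2(\pi/L). \tag{4}
$$

An eigenstate of momentum $(2\pi/L,0,0)$ minus its mirror image is odd, so its excitation energy also obeys (4).

### B. Trails

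In the Feynman–Kac expansion, a correlation function is a positive sum over worldlines. Open lines begin at **sources** $a^\dagger$ and end at **sinks** $a$.

Take two independent replicas with the same $t,U,\mu$. We call the labels $a,b$ colours. The replicas may have different sizes and boundary conditions. We need only a space-time **window** in which their lattices coincide.

Inside the window, put Poisson marks of rate $U$ on each pair consisting of an $a$-line and a $b$-line at the same site. This leaves the total weight unchanged. The Poisson normalisation supplies the factor $\exp(-U\int\sum_x n_x^an_x^b)$, so the weight in the window becomes

$$
t^{\#\text{hops}}\,U^{\#\text{marks}}\exp\Big(-\int d\tau\sum_x\big[\tfrac U2m_x(m_x-1)-\mu m_x\big]\Big). \tag{5}
$$

This expression does not depend on the colours. For labelled particles it is the Dyson expansion of the contact interaction $U(1-\frac12|e\rangle\langle e|)$, where $e=|ab\rangle+|ba\rangle$. The Bose factor $1/(N_a+N_b)!$ is also independent of the colours.

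A **trail** runs upward in time along $a$-lines and downward along $b$-lines, changing line at every mark. The trails partition the worldlines. An open trail begins at an $a$-source, a $b$-sink or the window boundary. It ends at an $a$-sink, a $b$-source or the window boundary.

To **switch** a segment of a trail is to exchange the colours along it. By (5), this preserves the weight. Its effects at the ends of the segment are as follows.

- A source or sink at an end passes to the other replica.
- A cut at the start creates an $a$-sink and a $b$-source.
- A cut at the finish creates an $a$-source and a $b$-sink, which we call a **junction**. Two trails leave a junction, and switching either one removes it.

We cut either on a prescribed time level or at a hop. In the second case the hop is removed, leaving a factor $t\,d\tau$ and the two new operators at the ends of its bond.

The switched segment can be recovered from the result with at most two choices per cut. It is recovered uniquely if one of its ends is a specified source or sink.

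### C. Two inequalities

Let $a$ carry $r$ sources and $r$ sinks, and let $b$ be the same system without sources. Take all of space-time as the window. The trail from the first source ends at a sink. Switching it and iterating gives the Gaussian inequality (compare [22])

$$
G(X_1,\dots,X_r;Y_1,\dots,Y_r)\le\sum_\pi\prod_iG(X_i,Y_{\pi i}). \tag{6}
$$

It holds for the vacuum as well. Take $\beta\to\infty$ at $\mu_0$, and note that a change of $\mu$ multiplies both sides by the same factor.

Next let $G$ and $G'$ belong to tori of sides $L$ and $L'$ at the same $\beta$. Use the window $|x|\le R$. Switch the trail from the source of $G'$ until it ends or first leaves the window. This gives a two-system version of the Simon–Lieb inequality [23],

$$
G'(y,\tau)\le G(y,\tau)\mathbf 1_{|y|\le R}+t\sum_{(u,u')}\int_0^\beta G(u,\sigma)\,G'(y-u',\tau-\sigma)\,d\sigma . \tag{7}
$$

The sum runs over both orientations of the bonds that leave the cube.

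Put $\phi_R=t\sum_{(u,u')}\int G(u,\sigma)\,d\sigma$. Since $\sum_R\phi_R\le6t\chi_L$, some $R\le R_0=\lceil12t\chi_L\rceil+1$ has $\phi_R\le\frac12$. Summing and iterating (7) shows that, whenever $L,L'\ge2R_0+4$,

$$
\chi_{L'}\le2\chi_L,\qquad G'(y,\tau)\le C\,2^{-|y|/(R_0+1)} . \tag{8}
$$

Now use (7) in both directions with $R=\frac12\min(L,L')-2$. It shows that $|G-G'|\le CR^2\beta\,2^{-R/(R_0+1)}$ on that cube. Thus **one torus with $\chi_L\ll L$ proves normality and determines the infinite-volume propagator.**

For the vacuum at $\mu_0$, the double commutator of the zero-momentum mode gives

$$
\Delta\,[\hat g(0,0^+)+\hat g(0,0^-)]\le2Un-6t-\mu_0 .
$$

Its susceptibility is therefore bounded, and (8) applies with $\beta\to\infty$. For $\mu\ge\mu_0$ we obtain

$$
\hat g(0,\tau)\le\begin{cases}Ce^{-(\mu_+^L-\mu)\tau},&\tau>0,\\ Ce^{-\Delta|\tau|},&\tau<0,\end{cases}\qquad g(y,\tau)\le Ce^{C|\tau|-c|y|}. \tag{9}
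$$

At $\mu_0$ the vacuum propagator decays exponentially in both space and time. By (7), its values on two tori $L\le L'$ then differ by $O(e^{-cL})$.

### D. Rare events

From now on, at least one replica is the vacuum. All time intervals are at most a power of $L$, and $g$ is bounded on them. Correlations of the other replica with finitely many insertions are at most a power of $L$. Summing over the positions of finitely many cuts costs another power of $L$. Equations (6) and (9) then give the following rule.

**Backward rule.** An event is negligible if, after switching, a vacuum replica has a source later than all its sinks by at least $\ell/2$. The same holds if it has a sink earlier than all its sources by that amount.

Suppose that $b$ is the vacuum without sources. Outside a negligible event, configurations are **regular**, meaning that they have the following three properties.

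1. **No trail descends by $\ell$.** Switch a descending segment between two integer levels and apply the backward rule.

2. **A segment confined to a time interval of length $\sigma$, with $\ell\le\sigma\le\ell^{31}$, has diameter at most $C_1\sigma$.** Otherwise, choose the four hops where it first attains the distances $jC_1\sigma/10$, $j=1,\dots,4$, from its start. Switch the pieces between the first two hops and between the last two. Every pairing in (6) then joins a new vacuum source to a new sink far from it. By (9), this costs $e^{-\sigma}$ when $C_1$ is large. *The same argument works if $b$ already has one source and one sink.*

3. **On integer levels, no site carries more than $\ell$ vacuum particles.** This follows from $\langle b_x^{\dagger r}b_x^r\rangle\le r!\,n^r$, a case of (6).

Consider the crossings of an integer level by one trail in a regular configuration. By properties 1 and 2, they lie in a ball of radius $C\ell$. Upward and downward crossings alternate, and the downward ones are $b$ particles. Their total number is therefore at most

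$$
M=C\ell^4. \tag{10}
$$

## IV. Treatment of the excitations

### A. The lowest band

Set $\mu=\mu_+^L$, so that $K\ge0$. In the sector with $nV+1$ particles, define

$$
P=e^{-\ell K},\qquad \Pi=\sum_uPa_u^\dagger|\Omega\rangle\langle\Omega|a_uP .
$$

We compare the matrix elements of $P^2$ and $\Pi$ in the occupation basis.

Let $a$ represent $\langle\xi'|P^2|\xi\rangle$ on the window $(-\ell,\ell)$, and let $b$ be the vacuum. Between nonnegative unit vectors, correlations of $a$ are bounded by powers of $L$, because $K\ge0$. Irregular configurations therefore contribute a matrix of negligible norm.

In a regular configuration, exactly one trail crosses the window, and it does so upward. Choose one of its crossings of level $0$. Switch the part before that crossing, together with all trails having both ends on the bottom. This exchanges the two boundary states at the bottom and produces a configuration of $\langle\xi'|\Pi|\xi\rangle$.

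Without the regularity condition, this operation is a bijection from configurations with one crossing trail and a chosen crossing onto the configurations of $\Pi$ in which no trail joins top and bottom. The irregular ones remain negligible, since there are at most $2nV+1$ crossings.

The other configurations of $\Pi$ are also negligible. If a trail descends from top to bottom, switch a piece from level $\ell-1$ to level $1$. If it ascends, switch a piece from $-\ell+1$ to $-1$. In either case one replica spends a time $\ell-2$ in the sector $nV-1$, where $K\ge2\Delta$.

Up to negligible norms, $P^2$ and $\Pi$ therefore equal nonnegative matrices $P_{\rm r}$ and $\Pi_{\rm r}$ that satisfy, entry by entry,

$$
P_{\rm r}\le\Pi_{\rm r}\le MP_{\rm r},\qquad P_{\rm r}\le P^2 .
$$

This is a Doeblin-type decomposition. It gives $0\le P_{\rm r}-\Pi_{\rm r}/M\le(1-1/M)P^2$ entrywise, and hence

$$
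\|P^2-\Pi/M\|\le1-1/M+\text{negligible}. \tag{11}
$$

At momentum $k$, the operator $\Pi$ is the rank-one operator $|Pv_k\rangle\langle Pv_k|$, where $v_k=a_k^\dagger\Omega$. By (11), $K$ has at most one eigenvalue $\varepsilon_k$ below $\gamma=1/(8\ell M)$ at that momentum.

Evaluating (11) in its eigenvector shows that the weight $Z_k$ of this eigenvector in $v_k$ is at least $\frac12$. At $k=0$ we have $\varepsilon_0=0$, and the weight $Z_L:=Z_0$ is at least $1-$negligible. Thus

$$
\hat g(k,\tau)=Z_ke^{-\varepsilon_k\tau}+O(e^{-\gamma\tau}), \tag{12}
$$

where the first term is absent if there is no such eigenvalue.

*Small momenta.* Put $s_0=\ell^6$ and $k_0=s_0^{-2}$. At the times $\sigma=s_0$ and $2s_0$, the remainder in (12) is negligible. By (9), $g$ is then concentrated on $|y|\le Cs_0$. Let

$$
W_\sigma=\frac{\sum_yy^2g(y,\sigma)}{6\sum_yg(y,\sigma)} .
$$

For $|k|\le k_0$, cubic symmetry gives

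$$
\ln\hat g(k,\sigma)=\ln Z_L-W_\sigma k^2+O(k^4s_0^4)+\text{negligible}.
$$

Comparing the two times, we find that $\varepsilon_k$ exists and

$$
\varepsilon_k=D_Lk^2+O(k^4s_0^3)+\text{negligible},\qquad Z_k=Z_L(1+o(1)), \tag{13}
$$

with $D_L=(W_{2s_0}-W_{s_0})/s_0$. Equation (4) implies $D_L\ge t-o(1)$.

For $L\le L'\le L^2$ we may use the same $s_0$ on both tori. The numbers $\mu_+^L$, $Z_L$ and $D_L$ are read off from the propagator at $\mu_0$ at the times $s_0$ and $2s_0$. There the two tori agree up to $O(e^{-cL})$. Changing $s_0$ to the value belonging to $L'$ changes $D_{L'}$ by $O(1/L')$, by (13) at $|k|=2\pi/L'$. Iterating along $L,L^2,L^4,\dots$ proves that the limits

$$
\mu_+,\qquad Z\ge1,\qquad D\ge t
$$

exist. The errors in $\mu_+$ and $Z$ are negligible.

*Large momenta.* Take $\sigma=s_0^{10}$ and put $h=\sum_{y:\,y_1=0}g(y,\sigma)$. Average $\hat g((\kappa,0,0),\sigma)$ with triangular weights over $|\kappa|\le k_0$. These weights have a nonnegative Fourier transform, so (13) gives $h\le C/(k_0\sqrt\sigma)$.

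If $|k_1|>k_0$, the monotonicity of $g$ and summation by parts give

$$
\hat g(k,\sigma)\le Ch/k_0\le C/s_0 .
$$

An eigenvalue below $1/\sigma$ would contribute at least $1/(2e)$. Hence there is none when $|k|>k_0$.

Restoring $\mu$, we conclude that for fixed $c>0$ and $L^c\le\tau\le L$,

$$
e^{(\mu_+-\mu)\tau}\hat g(k,\tau)=Ze^{-Dk^2\tau}+o(1),\qquad e^{(\mu_+-\mu)\tau}g(y,\tau)=\frac{Z\,[e^{-y^2/4D\tau}+o(1)]}{(4\pi D\tau)^{3/2}}, \tag{14}
$$

uniformly in $k$ and $y$.

### B. Unwinding the thermal circle

Fix $p\ge1$ and take $L=2\lceil\beta^{p+3}\rceil$. Let $a$ be thermal, with a source at $X=(0,0)$ and a sink at $Y=(y,\tau)$. Let $b$ be the vacuum on the infinite time axis. We shall transfer the trail of the source to $b$ in short steps.

The lifts of $Y$ to the time axis are $Y_w=(y,\tau+w\beta)$, with $w\in\mathbb Z$. Introduce the levels $\tau_j=(2j-1)\ell$. By continuity, we may assume that no $Y_w$ lies on a level. Step $0$ uses the window $(\tau_0,\tau_1)$, and step $j\ge1$ uses $(\tau_{j-1},\tau_{j+1})$. Each window is shorter than $\beta$, so it is a window of both replicas.

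For $j\ge1$, consider pairs in which $b$ propagates from $X$ to $(u,\tau_j)$, and $a$ propagates from there to $Y$. Of the two trails leaving this junction, the **rear** trail starts downward and the **front** trail starts upward. A trail reaches **floor** $i\ge1$ when it reaches $\tau_i$. It reaches floor $0$ when it ends at $X$ without touching $\tau_0$.

Let $A_j$ be the weight, summed over $u$, of the event that the rear trail reaches floor $j-1$ before returning to $\tau_j$. This event involves only the marks between $\tau_{j-1}$ and $\tau_j$. It therefore has the same meaning in steps $j-1$ and $j$. Put $A_0=G(Y)$, with the trail from $X$ as its front trail.

In a configuration counted by $A_j$, follow the front trail. There are three possibilities.

1. *It reaches $\tau_{j+1}$.* Switch it up to that point. The result is counted by $A_{j+1}$. This map is injective: for $j\ge1$, the old junction is the last crossing of $\tau_j$ by the new rear trail before it reaches floor $j-1$.

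2. *It ends at some $Y_w$.* Switch all of it. Now $a$ has no sources, and $b$ contributes to $g(Y_w)$. The old junction is recovered in the same way. A lift between $\tau_i$ and $\tau_{i+1}$ can arise in steps $i$ and $i+1$, but the two images are disjoint. Only in the second does the trail from $Y_w$ touch $\tau_{i+1}$ before floor $i$.

3. *It reaches the bottom of the window.* This is negligible by the backward rule. For $j\le1$, switching the front trail gives $b$ a sink at time $-\ell$. For $j\ge2$, switch both trails down to $\tau_{j-1}$. Then $b$ has a source at $\tau_j$ and all its sinks at $\tau_{j-1}$.

Consequently, for any $J$ with $\tau_J\le L$,

$$
G(Y)\le g_{\rm per}(Y)+A_J+\text{negligible},\qquad g_{\rm per}(Y)=\sum_{w:\ \tau+w\beta<\tau_J}g(Y_w). \tag{15}
$$

*The reverse inequality.* We now identify the configurations missed by maps 1 and 2. Those in which a rear trail, or the trail from $Y_w$, reaches $\tau_0$ are negligible as above. The others are of two kinds.

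- **Type I.** A configuration of $A_{j+1}$ whose rear trail reaches $\tau_j$ and then returns to $\tau_{j+1}$ within the window.
- **Type II.** A configuration of $g(Y_w)$ whose trail climbs from one level to the next before moving more than $4\ell$ in time from $Y_w$.

The rear trail of $A_{j+1}$ might instead end at $Y_w$. Switching it maps this case injectively into type II, so it needs no separate estimate.

In both types, switch the climbing segment, which runs from a point $v$ to a point $u'$ one level higher. By property 2, both points lie within $C\ell$ of the sink of $b$. Replica $a$ gains a sink at $v$ and a source at $u'$.

In every pairing (6) for $a$, the sink $v$ is joined to a source lying $2\ell$ later. This contributes at most

$$
\eta=\sup\{G(y,\tau):-3\beta/4\le\tau\le-\ell\}.
$$

In the pairings for $b$, the factor that starts at the new source $v$ is bounded. Therefore

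$$
G(Y)\ge\sum_{\tau_0<\tau+w\beta<\tau_{J-1}}g(Y_w)-\mathcal E(Y)-\text{negligible}, \tag{16}
$$

where

$$
\mathcal E(Y)=\eta\,\ell^C\Big[\sum_{j=1}^J\ \sum_{|u-u'|\le C\ell}g(u,\tau_j)\,G(y-u',\tau-\tau_j)+\sum_w\sum_{Y'}g(Y')\Big]. \tag{17}
$$

Here $w$ runs over the lifts between $\tau_0$ and $\tau_J$. The point $Y'$ runs over $Y_w$ and the points on levels within $C\ell$ of it.

*The scaling window.* Take $p=1$, $\tau_J\approx\beta^2$ and $\mu=\mu_+-\alpha T$ with fixed $\alpha>0$. Then $A_J$ is negligible by (9). Equations (9), (14) and (15) give

$$
\hat G(0,\tau)\le C,\qquad\eta\le C\beta^{-3/2}.
$$

Summing (17) over $y$ yields

$$
\sup_\tau\sum_y|G(y,\tau)-g_{\rm per}(y,\tau)|\le\beta^{-1/2}\ell^C. \tag{18}
$$

For $-\beta/4\le\tau\le-\ell$ we also have a pointwise estimate. In (17), use $G\le\eta$ when $\tau_j\le\beta/2$, and use (14) for $g$ when $\tau_j>\beta/2$. This gives $\mathcal E\le\beta^{-2}\ell^C$. Hence, for $|y|\le\ell^{31}$ and $\ell\le-\tau\le\ell^{31}$,

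$$
G(y,\tau)=Z\nu\,(1+o(1)),\qquad\nu=\Big(\frac T{4\pi D}\Big)^{3/2}{\rm Li}_{3/2}(e^{-\alpha}). \tag{19}
$$

### C. Counting the particles

We show that the excess density is $\nu$, so that the factor $Z$ in (19) drops out.

Keep the parameters of the scaling window. Let $a$ be thermal and $b$ the vacuum, both without sources. Use the window $(-s,2s)$ with $s=\ell^{30}$, and call a trail from its bottom to its top a **strand**. In a regular configuration, $N_a-nV$ is the number of strands. By (6), every moment of $N_a$ is bounded by a power of $L$. Irregular configurations can therefore be ignored in the expectations below.

For a strand, let $z_i$ be the number of its crossings of level $i$. Let $\bar z$ be the average of $z_i$ over $1\le i\le s$. Then $1\le z_i\le M$.

*Second moment.* Suppose $i'-i\ge\ell^6$. Switch a strand between a crossing $v$ of level $i$ and a crossing $u$ of level $i'$. This maps the marked strands injectively into configurations of total weight $\sum_{v,u}g(v,u)G(u,v)$.

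Conversely, consider the two trails leaving the junction $u$ in such a configuration. If one ends at $v$, switching it restores a pair without sources. When that pair is regular, it contains the required strand.

Otherwise both trails leave the window. An exit through the bottom is negligible by the backward rule. If both exit through the top, switch both up to level $i'+\ell$. Then $a$ has two sources later than both its sinks, and (6) and property 2 bound the total weight by $V\eta^2\ell^C=o(V\nu)$.

By (12) and (19), it follows that

$$
\Big\langle\sum_{\rm strands}z_iz_{i'}\Big\rangle=VZ^2\nu\,(1+o(1)).
$$

The pairs with $|i-i'|<\ell^6$ contribute at most $2\ell^6M^2/s=o(1)$ per strand to $\bar z^{\,2}$. Thus

$$
\Big\langle\sum_{\rm strands}\bar z^{\,2}\Big\rangle=VZ^2\nu\,(1+o(1))+o(1)\,\langle\#\text{strands}\rangle . \tag{20}
$$

*Concentration.* Call a strand **bad** if $|\bar z-Z|>1/\ell$. Switch a bad strand from its bottom point $v$ to its top point $u$. Now $b$ propagates from $v$ to $u$, and $a$ propagates backward from $u$ to $v$.

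Let $Q$ be the box of spatial radius $Cs$ about $v$, between the levels $-2\ell$ and $s+2\ell$. It contains a segment that descends from its top to its bottom and has $|\bar z-Z|>1/\ell$. Call this event $\mathcal B$. It depends only on the lines and marks in $Q$.

We first replace $a$ in $Q$ by an independent vacuum $b'$. In the pair $(a,b')$, switching all closed trails preserves the weight. It exchanges the two replicas in $Q$ unless an open trail meets $Q$.

Such a trail cannot descend by $\ell$, apart from a negligible event. It must therefore climb from level $s+3\ell$ to $s+4\ell$ within distance $Cs$ of $v$. After that piece is switched, both sources of $a$ are later than both its sinks. Its weight is thus at most $\eta^2\ell^C$. Writing $\mathbf w$ for weights in the pair $(b',b)$, we obtain

$$
\langle\#\text{bad strands}\rangle\le C\eta\sum_{v,u}\mathbf w(\mathcal B)+V\eta^2\ell^C. \tag{21}
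$$

For the pair $(b',b)$, use the larger window $(-2s,3s)$. The regularity properties apply with the colours exchanged, so no trail climbs by $\ell$. By the backward rule, no trail descends across either outer margin of length $s$. Outside a negligible event, the segment in $\mathcal B$ therefore belongs to the trail from $u$ to $v$. It contains all the crossings of the levels $1,\dots,s$ by that trail.

Fix $v$ and sum over $u$. The total weight is $Z+O(s/\beta)$.

Switching this trail from $u$ to a crossing $x$ of level $i$ gives

$$
\sum_u\mathbf w(z_i)=\sum_{x,u}g(v,x)g(x,u)+\text{negligible}=Z^2+O(s/\beta).
$$

This is an equality because the two trails leaving $x$ must end at $u$ and $v$. An exit through either margin is negligible by the backward rule.

For $i'-i\ge\ell^6$, switch instead between crossings $x'$ of level $i'$ and $x$ of level $i$. Equation (6) gives

$$
\sum_u\mathbf w(z_iz_{i'})\le\sum_{x,x',u}g(v,x)g(x,x')g(x',u)+\text{negligible}=Z^3+O(s/\beta).
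$$

Using (10) for the remaining pairs of levels, we find

$$
\sum_u\mathbf w\big((\bar z-Z)^2\big)\le C\ell^6M^2/s=C\ell^{-16}.
$$

Chebyshev's inequality and (21) now bound the mean number of bad strands by $CV\nu\ell^{-14}$. Even after multiplication by $M^2$, this is $o(V\nu)$. All other strands have $\bar z=Z+o(1)$, so (20) gives

$$
\rho-n=\nu\,(1+o(1)). \tag{22}
$$

## V. Results

Let $n_k^0$ be the ground-state momentum distribution of the Mott insulator.

**Theorem.** *Assume (2). The limits $\mu_\pm=\lim_L\mu_\pm^L$ exist. The lowest particle and hole excitations have limiting weights $Z_\pm\ge1$ and dispersions $D_\pm k^2$ at small momentum, with $D_\pm\ge t$. The following statements hold.*

*(a) For every $p\ge1$ there is $T_0>0$ such that all points with*

$$
0<T\le T_0,\qquad\mu_-+T^p\le\mu\le\mu_+-T^p
$$

*are normal.*

*(b) Let $\mu=\mu_\pm\mp\alpha T$ with $\alpha>0$. Take the thermodynamic limit first and then $T\to0$. Uniformly in $k\in[-\pi,\pi]^3$ and for $\alpha$ in compact subsets of $(0,\infty)$,*

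$$
\rho=n\pm\Big(\frac T{4\pi D_\pm}\Big)^{3/2}\big[{\rm Li}_{3/2}(e^{-\alpha})+o(1)\big], \tag{23}
$$

$$
n_k=n_k^0+\frac{Z_\pm}{e^{\alpha+D_\pm k^2/T}-1}+o(1),\qquad T\chi=\frac{Z_\pm}\alpha+o(1). \tag{24}
$$

*(c) If $\mu=\mu_\pm\mp\alpha T$ with fixed $\alpha\le0$, then $\liminf_{L\to\infty}T\chi_L\to\infty$ as $T\to0$.*

*Proof.* The statements about the ground state were obtained in Sec. IV A.

For (a), take $L=2\lceil\beta^{p+3}\rceil$ and $\tau_J\approx\beta^{p+1}$. Then $A_J$ is negligible. Equations (15) and (9) give $\chi_L\le C\beta^p\ll L$, and normality follows from Sec. III C.

For (b), Eq. (22) is (23) on the torus $L=2\lceil\beta^4\rceil$. Inserting (12) and (14) in (18) gives (24) on that torus. There $\chi_L\le C\beta$, so (7) and (8) transfer the propagator to infinite volume with negligible error. They also give $\sum_y|y|G(y,0^-)\le\beta^C$ with correlation length $O(\beta)$; since the weight outside $|y|\le\beta^2$ is negligible, (24) extends from the momentum grid of spacing $2\pi/L$ to all $k$. All the estimates are locally uniform in $\alpha$.

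For (c), suppose that along a sequence $T\to0$ there are arbitrarily large tori with susceptibility at most $A\beta$. By (8), $\chi_L\le2A\beta$ on the torus $L=2\lceil\beta^4\rceil$. Convexity in $\tau$ then bounds $\hat G(0,\tau)$ on $[\beta/16,15\beta/16]$.

Switch the trail from the source against the vacuum in the window $(-7\beta/8,\beta/16)$. For $-3\beta/4\le\tau\le-\ell$, this gives

$$
G(y,\tau)\le g(y,\tau)+\sum_ug(u,\beta/16)\,G(y-u,\tau-\beta/16)+\text{negligible}.
$$

By (14), $\eta\le C\beta^{-3/2}$.

Now apply (16) with $\tau_J\approx3A\beta$, a range on which $g$ is bounded. Sum over $y$ and integrate over $\tau$. The error (17) contributes $O(\beta^{1/2}\ell^C)$, so

$$
\chi_L\ge3AZ\beta\,(1-o(1)).
$$

This contradicts $\chi_L\le2A\beta$, because $Z\ge1$.

At the lower edge, it is forward propagation in the vacuum that decays exponentially. Interchange "up" and "down", and replace $\tau$ by $-\tau$, throughout Secs. III D and IV. The added particle becomes a hole, and $v_k=a_k\Omega$. The switching rules and Eqs. (4) and (6)–(8) are unchanged. Each strand now contributes $-1$ to $N_a-nV$, which gives the lower signs. ∎

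The theorem fixes the low-temperature phase diagram at constant filling. Define the Einstein temperature of the dopants by

$$
T_E^\pm(\delta)=4\pi D_\pm\Big(\frac\delta{\zeta(3/2)}\Big)^{2/3}. \tag{25}
$$

**Corollary.** *For every $\epsilon>0$ there is $T_0>0$ such that the system at filling $n\pm\delta$ is normal whenever*

$$
(1+\epsilon)\,T_E^\pm(\delta)\le T\le T_0 .
$$

*If $\delta\to0$ with $T/T_E^\pm=\vartheta>1$ fixed, then (24) holds with $\alpha$ determined by ${\rm Li}_{3/2}(e^{-\alpha})=\zeta(3/2)\,\vartheta^{-3/2}$.*

*Proof.* Choose $\alpha>0$ so small that ${\rm Li}_{3/2}(e^{-\alpha})>\zeta(3/2)(1+\epsilon)^{-3/2}$. By (23), the given filling lies strictly between the densities at $\mu_-+\alpha T$ and $\mu_+-\alpha T$. The density is monotone in $\mu$, so part (a) with $p=2$ applies. The second statement follows from monotonicity and the local uniformity in (b). ∎

As $\vartheta\downarrow1$, we have $\alpha\downarrow0$. The limiting zero-momentum occupation then diverges, as does the ratio of the coherence length $\sqrt{D_\pm/(\alpha T)}$ to the thermal wavelength. Thus (25) is the exact threshold of the scaling limit, including its numerical constant.

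The bound $D_\pm\ge t$ says that the quasiparticle mass $1/(2D_\pm)$ never exceeds the bare mass $1/(2t)$. It also gives a test of approximate theories. In the notation of [4], the soft mode has curvature $(12t+\bar\mu)t/(2U|\upsilon|)$. At the lower edge of the first lobe this tends to $t/2$ for small $t/U$, which violates the exact bound by a factor of two. Table I compares the scope of the available approaches.

**Table I.** Descriptions of the normal fluid near a Mott lobe.

| Approach | Range of hopping | Thermal scaling at the edge | Status |
|---|---|---|---|
| Quantum rotors [4] | strong coupling | approximate coefficients | uncontrolled closure |
| Renormalisation group [7] | up to the tip | dilute-gas law | truncated flow |
| Cluster expansions [9,10] | small $t/U$ | not reached | proof |
| This work | every hopping below the tip | Eqs. (23)–(25) | proof |

## VI. Final remarks and outlook

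We have shown that a Mott gap alone forces the low-temperature normal fluid to fill the exact lobe. At either edge, that fluid becomes an ideal Bose gas of quasiparticles. All dependence on the interaction is contained in the ground-state quantities $\mu_\pm$, $D_\pm$, $Z_\pm$ and $n_k^0$. Ground-state calculations such as those of [5,7] therefore determine the finite-temperature asymptotics with no further input.

The result has three limits. Below $T_E^\pm$ we have not proved off-diagonal long-range order. For the condensation temperature itself, (25) is therefore an asymptotic upper bound within the range $T\le T_0$. The constants depend on the gap, so the tip is excluded. Finally, the shift of the transition caused by quasiparticle scattering lies beyond our accuracy. In the present representation that shift is carried by the climbing trails of Eq. (17), and evaluating their weight is the natural next step.

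## References

[1] D. Jaksch, C. Bruder, J. I. Cirac, C. W. Gardiner and P. Zoller, Phys. Rev. Lett. **81**, 3108 (1998).

[2] M. Greiner, O. Mandel, T. Esslinger, T. W. Hänsch and I. Bloch, Nature **415**, 39 (2002).

[3] M. P. A. Fisher, P. B. Weichman, G. Grinstein and D. S. Fisher, Phys. Rev. B **40**, 546 (1989).

[4] T. P. Polak and T. K. Kopeć, arXiv:1006.0357.

[5] B. Capogrosso-Sansone, N. V. Prokof'ev and B. V. Svistunov, Phys. Rev. B **75**, 134302 (2007).

[6] F. Gerbier, Phys. Rev. Lett. **99**, 120405 (2007).

[7] A. Rançon and N. Dupuis, arXiv:1107.1314 and arXiv:1207.2053.

[8] *Strong-coupling RPA theory of a Bose gas near the superfluid–Mott-insulator transition: universal thermodynamics and two-body contact*, arXiv:2501.14887.

[9] D. Ueltschi, *Analyticity in Hubbard models*, arXiv:cond-mat/9810320.

[10] R. Fernández, J. Fröhlich and D. Ueltschi, *Mott transition in lattice boson models*, arXiv:math-ph/0509060.

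[11] X.-H. Tong, T. Kuwahara and Z. Gong, arXiv:2411.10759.

[12] R. Seiringer and D. Ueltschi, Phys. Rev. B **80**, 014502 (2009).

[13] P. T. Nam, T. T. Nguyen, I. Stuhl and Y. Suhov, arXiv:2611.21916.

[14] OpenAI, *Bose–Einstein condensation at positive temperature in the dilute hard-sphere gas*, preprint, github.com/openai/math (2026).

[15] J. Ginibre, Commun. Math. Phys. **16**, 310 (1970). For duplication in the one-site BH problem, see arXiv:2612.31448 and the work of Miyao cited there.

[16] R. B. Griffiths, C. A. Hurst and S. Sherman, J. Math. Phys. **11**, 790 (1970); M. Aizenman, Commun. Math. Phys. **86**, 1 (1982).

[17] D. van Engelenburg and M. Lis, Commun. Math. Phys. **399**, 85 (2023).

[18] M. Aizenman and B. Nachtergaele, Commun. Math. Phys. **164**, 17 (1994); D. Ueltschi, J. Math. Phys. **54**, 083301 (2013).

[19] *Geometric Correlation Inequalities for the Quantum XY and Dimer models*, arXiv:2612.37706.

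[20] N. V. Prokof'ev, B. V. Svistunov and I. S. Tupitsyn, JETP **87**, 310 (1998).

[21] A. Messager and S. Miracle-Solé, J. Stat. Phys. **17**, 245 (1977).

[22] C. M. Newman, Z. Wahrscheinlichkeitstheorie verw. Gebiete **33**, 75 (1975).

[23] B. Simon, Commun. Math. Phys. **77**, 111 (1980); E. H. Lieb, Commun. Math. Phys. **77**, 127 (1980).
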